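\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Le}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Almost sure local well-posedness for incompressible elastodynamics below Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We consider incompressible neo-Hookean elastodynamics on $\T^d$, $d\ge2$. The scaling-critical regularity of the velocity is $d/2$, and the known local theory lies above it. We prove that Gaussian initial velocities of any regularity $s>1/2$ almost surely generate a unique local solution. The threshold is independent of the dimension, and the velocity need not be Lipschitz. For data of size $\varepsilon$, the solution exists up to time $\varepsilon^{-2+}$ with high probability. The proof recovers the loss in Sobolev's embedding for all Picard iterates at once. It uses Gaussian concentration conditional on the low frequencies, and an exact cancellation under translations of the high frequencies.
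\end{abstract}

\section{Introduction}

The motion of an incompressible neo-Hookean material, started from an unstrained state, is governed by
\begin{equation}\label{eq:L}
\begin{cases}
\partial_t^2\phi-\Delta\phi+(\nabla q)\circ\phi=0,\qquad \det D\phi=1,\qquad (t,x)\in\R\times\T^d,\\
\phi|_{t=0}=\id,\quad \partial_t\phi|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $d\ge2$, $\T=\R/2\pi\Z$, and both the displacement $\phi-\id$ and the pressure $q$ are periodic. The velocity $u=\partial_t\phi\circ\phi^{-1}$ and the fields $F_j=\partial_j\phi\circ\phi^{-1}$ solve the quasilinear system
\begin{equation}\label{eq:E}
\begin{cases}
\partial_tu+\dv\big(u\otimes u-\sum_{j=1}^dF_j\otimes F_j\big)+\nabla q=0,\\
\partial_tF_j+\dv(F_j\otimes u-u\otimes F_j)=0,\qquad \dv u=\dv F_j=0.
\end{cases}
\end{equation}

For small, smooth and localized data on $\R^2$ and $\R^3$, solutions are global \cite{Ebin,Lei,ST}. Our interest is in rough data. The energy method applies to velocities in $H^s$ with $s>d/2+1$, and the scaling-critical exponent is $s=d/2$. Andersson and Kapitanski \cite{AK} reached $s>7/4$ for $d=2$ and $s>2$ for $d=3$, under additional assumptions on the vorticities. The best result known to us is due to Zhang, who found a null form of wave map type in the pressure.

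\begin{thm}[\cite{Zhang}]\label{thm:Z}
Let $d=2,3$. The incompressible neo-Hookean system on $\R^d$ is locally well-posed for initial displacement and velocity in $H^{s+1}\times H^s$ if $s>(d+1)/2$. For small data, it suffices that $s>d/2$.
\end{thm}

We ask whether typical data can be taken below the scaling exponent. For semilinear equations, such questions go back to Bourgain \cite{Bourgain} and Burq and Tzvetkov \cite{BT}. Wave equations with derivative nonlinearities were studied in \cite{Bringmann,CCMNS}, and one-dimensional wave maps with Brownian data in \cite{BLS}. Deng, Nahmod and Yue \cite{DNY1,DNY2} developed a nearly optimal theory for semilinear Schr\"odinger equations. The extension of the random data theory to quasilinear equations is among the problems raised at the end of \cite{DNY2}. We carry it out for \eqref{eq:E}.

Let $g_k$, $k\in\Z^d\setminus\{0\}$, be standard complex Gaussian vectors in $\mathbb C^d$, independent except that $g_{-k}=\overline{g_k}$. A \emph{Gaussian field of regularity $s$} is a series
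\begin{equation}\label{eq:data}
\sum_{k\ne0}A_kg_ke^{ik\cdot x},\qquad A_{-k}=\overline{A_k},\qquad k^{\top}A_k=0,\qquad |A_k|\le|k|^{-s-d/2},
\end{equation}
with deterministic $d\times d$ matrices $A_k$. In the model case, $A_k$ is $|k|^{-s-d/2}$ times the projection onto $k^\perp$. Then the field almost surely belongs to $C^r$ for all $r<s$, but not to $H^s$. In particular, it is not Lipschitz if $s\le1$.

Let $J$ be a compact interval. We call $\phi$ a \emph{$C^r$-solution} on $J$ if $\phi-\id\in C^1(J\times\T^d;\R^d)$, $\nabla_{t,x}\phi\in L^\infty(J;C^r)$, each $\phi(t)$ is a volume-preserving diffeomorphism, and \eqref{eq:E} holds in distributions.

\begin{thm}[Main theorem]\label{thm:main}
Let $d\ge2$ and $1/2<r<s\le1$, and let $u_0$ be a Gaussian field of regularity $s$. There are $C,c>0$ such that, for every $0<T\le1$, the following holds outside an event of probability at most $C\exp(-cT^{-2r})$.
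\begin{enumerate}
\item[(i)] Problem \eqref{eq:L} has a unique $C^r$-solution $\phi$ on $[-T,T]$.
\item[(ii)] For every dyadic $K\ge1$, the truncation of $u_0$ to the frequencies $|k|\le K$ generates a classical solution $\phi^K$ on $[-T,T]$. Moreover, $\nabla_{t,x}\phi^K\to\nabla_{t,x}\phi$ in $C([-T,T];C^r)$ as $K\to\infty$.
\end{enumerate}
In particular, (i) and (ii) almost surely hold for some $T>0$.
\end{thm}

Compared with the small data exponent in Theorem \ref{thm:Z}, the gain is $(d-1)/2$ derivatives. The assumption $s\le1$ is no restriction, since \eqref{eq:data} only requires an upper bound on $A_k$.

We can also include a random initial strain and treat long times. Because of the constraint, only the divergence-free parts of the initial displacement and velocity can be prescribed freely. We write $\Le$ for the orthogonal projection onto divergence-free fields of mean zero.

\begin{thm}[Almost cubic lifespan]\label{thm:long}
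Let $d,r,s$ be as above, let $0\le\gamma<1/r$, and let $h_0,h_1$ be independent Gaussian fields of regularity $s$. There are $C,c>0$ such that, for every $0<\varepsilon\le1$, outside an event of probability at most $C\exp(-c\varepsilon^{-c})$ there is a $C^r$-solution on $[-\varepsilon^{-\gamma},\varepsilon^{-\gamma}]$ with
\[
\Le(\phi(0)-\id)=\varepsilon|\nabla|^{-1}h_0,\qquad \Le\partial_t\phi(0)=\varepsilon h_1.
\]
\end{thm}

Every $\gamma<2$ is allowed if $r$ is close enough to $1/2$.

\begin{rem}
For $d\ge3$, Theorem \ref{thm:main}(i) fails for general $u_0\in C^s$. Take $u_0=f(x_1,\dots,x_{d-1})e_d$. By uniqueness (Proposition \ref{prop:uniq}), the displacement and pressure of a $C^r$-solution are independent of $x_d$. Hence $\partial_t\phi_d=\cos(t|\nabla|)f$. In $d-1$ variables, this operator loses $(d-2)/2>s-r$ derivatives on H\"older spaces \cite{Miyachi}. On the other hand, we prove no ill-posedness result for Gaussian data with $s\le1/2$.
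\end{rem}

We now describe the proof. A low-frequency strain changes the polarization of a high-frequency shear wave. For this reason, one cannot expect the nonlinear part of the solution to be smoother than the data. We therefore work at the regularity of the data throughout.

The displacement gradient $U=D\phi-I$ solves a fixed point equation whose nonlinearity $\Gamma$ is polynomial and commutes with spatial translations. For small $U$ and $V$, we prove
\[
\|\Gamma(U)-\Gamma(V)\|_{\X}\lesssim(\|U\|_{\Y}+\|V\|_{\Y})\|U-V\|_{\X}.
\]
Here $\X$ is based on $L^2_x$, $\Y$ is based on $L^\infty_x$, and both carry about $r$ derivatives. It remains to bound the Picard iterates $U_n$ in $\Y$. At spatial frequency $M$, Bernstein's inequality loses a factor $M^{d/2}$, which we recover in three steps.

First, the iteration contracts rapidly in $\X$. Up to a negligible error, we may thus replace $U_n$ by an earlier iterate, of degree at most $M^\delta$ in the data.

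Second, we condition on the Gaussians with $|k|\le K\sim M^{1-\delta}$. On the set where the previous iterates are bounded in $\Y$, a point value of the frequency $M$ component is Lipschitz in the remaining Gaussians. Its Lipschitz constant contains the factor $M^{d/2}K^{-d/2}$, which is now harmless. Hence this value concentrates around a constant.

Third, we show that the constant is small. Translating the frequencies above $K$ does not change their law. The average over these translations has frequency at most $M^\delta K$, so its component at frequency $M$ vanishes.

\begin{rem}
Several ingredients have precedents. Bringmann \cite{Bringmann} conditioned on the low-frequency Gaussians to estimate a high-frequency evolution in the absence of nonlinear smoothing; see also \cite{DNY1}. Concentration of measure is used for linear probabilistic Sobolev embeddings in \cite{BL}. The reduction in Section \ref{sec:red} is the elastic version of Cauchy's formulation of the Euler equations, as used in \cite{FZ}. Our norms are variants of the wave-Sobolev norms of \cite{KM} and the product H\"older norms of \cite{BLS}. The uniqueness proof uses the cancellation behind the double regularity of the pressure \cite{CDR,Constantin}.
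\end{rem}

\section{Notation and preliminaries}

We fix $d\ge2$ and $1/2<r<s\le1$, and set
\begin{equation}\label{eq:par}
\sigma=\frac{s-r}2,\qquad \delta=\frac{\sigma}{d+1},\qquad \kappa=\delta\sigma.
\end{equation}
Unless indicated otherwise, constants depend only on $d,r,s$. We write $(Dv)_{ij}=\partial_jv_i$, $(\dv U)_i=\partial_jU_{ij}$ and $\vartheta_yv(x)=v(x+y)$. The operator $\Delta^{-1}$ annihilates constants. We denote by $P_{\le K}$ the sharp projection onto $|k|\le K$, and put $P_{>K}=1-P_{\le K}$, $P_1=P_{\le1}$, and $P_M=P_{\le M}-P_{\le M/2}$ for dyadic $M\ge2$.

Given $T>0$, we rescale $[-T,T]$ to $[-1,1]$ and regard the latter as a subset of $\T$. Accordingly,
\[
\Box=\partial_t^2-T^2\Delta,\qquad \omega=T|k|.
\]
In Sections 2--5 and 7, all space-time functions being estimated are smooth on $\T^{1+d}$, and all constants are uniform in $T\in(0,\infty)$.

\subsection{Function spaces}

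For a space-time frequency $\zeta=(\tau,k)$, let
\[
\nu(\zeta)=(1+\tau^2+\omega^2)^{1/2},\qquad w(\zeta)=\jb{\tau-\omega}\jb{\tau+\omega}=|(1+i\tau)^2+\omega^2|.
\]
Since $w^2=1+2\tau^2+2\omega^2+(\tau^2-\omega^2)^2$, we have $\nu\le w\le\nu^2$ and $w\sim\nu+|\tau^2-\omega^2|$. Expanding the quadratic form $\tau^2-T^2|k|^2$ gives
\begin{equation}\label{eq:sub}
\nu(\zeta+\zeta')\le\nu(\zeta)+\nu(\zeta'),\qquad w(\zeta+\zeta')\lesssim w(\zeta)w(\zeta').
\end{equation}

Let $\psi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\psi_1=\psi$ and $\psi_N=\psi(\cdot/N)-\psi(2\cdot/N)$ for dyadic $N\ge2$. Let $Q_{N,L}$ be the multiplier with symbol $\psi_N(\nu)\psi_L(w)$. It vanishes unless $N\lesssim L\lesssim N^2$, and we only consider such pairs. For $b\in\{r-1,r\}$ and $0\le\alpha\le d+3$, define
\[
\|v\|_{\X^{b,\alpha}}=\sup_{N,L}N^\alpha L^b\|Q_{N,L}v\|_{L^\infty_tL^2_x},\qquad
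\|v\|_{\Y^b}=\sup_{N,L}N^\kappa L^b\|Q_{N,L}v\|_{L^\infty_{t,x}}.
\]
We abbreviate $\X^b=\X^{b,0}$. The two main norms are
\[
\|v\|_\X=\|v\|_{\X^r},\qquad \|v\|_\Y=\|v\|_{\Y^r}+\|\Box v\|_{\Y^{r-1}}.
\]
Note that $\|v\|_{L^\infty}\lesssim\|v\|_\Y$.

\begin{lem}\label{lem:mult}
The operators $Q_{N,L}$ are uniformly bounded on $L^\infty_tL^2_x$. With $\Box_1=(\partial_t+1)^2-T^2\Delta$, we have
\[
\|\Box v\|_{\X^{r-1,\alpha}}\lesssim\|v\|_{\X^{r,\alpha}},\qquad \|\Box_1^{-1}v\|_{\X^{r,\alpha}}\lesssim\|v\|_{\X^{r-1,\alpha}}.
\]
Spatial multipliers with bounded symbol, and multiplication by a fixed smooth function of $t$, are bounded on $\X^{b,\alpha}$.
\end{lem}

\begin{proof}
Let $\mu=L/N$ and regard $\tau$ as a real variable. On the support of $\psi_N(\nu)\psi_L(w)$, we have $\jb{|\tau|+\omega}\sim N$ and $\jb{|\tau|-\omega}\sim\mu\lesssim N$. Let $\mathfrak m$ be this symbol multiplied by one of
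\[
1,\qquad L^{-1}(\omega^2-\tau^2),\qquad L\big((1+i\tau)^2+\omega^2\big)^{-1}.
\]
For fixed $k$, the support of $\mathfrak m$ has measure $O(\mu)$, and $|\partial_\tau^j\mathfrak m|\lesssim\mu^{-j}$ for $j\le2$. Its inverse Fourier transform in $\tau$ is therefore $O(\mu\jb{\mu t}^{-2})$, uniformly in $k$. The multiplier acts by convolution over $t\in\R$ with this kernel. By Minkowski's inequality and Plancherel's theorem, it is bounded on $L^\infty_tL^2_x$. Each block overlaps only boundedly many others, so the first three claims follow.

The claim on spatial multipliers is Plancherel's theorem. By \eqref{eq:sub}, multiplication by $e^{ijt}$ changes $\nu$ and $w$ by a factor at most $C\jb j^2$ in either direction. Its norm on $\X^{b,\alpha}$ is thus $O(\jb j^C)$, and we can sum a smooth Fourier series.
\end{proof}

Together with Bernstein's inequality, the lemma gives
\begin{equation}\label{eq:bern}
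L^r\|P_MQ_{N,L}v\|_{L^\infty}+L^{r-1}\|P_MQ_{N,L}\Box v\|_{L^\infty}\lesssim M^{d/2}N^{-\alpha}\|v\|_{\X^{r,\alpha}}.
\end{equation}

\subsection{Linear estimates}

Fix a real $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Let $W(f,g)$ be the periodic extension of
\[
\chi(t)\Big(\cos(tT|\nabla|)f+\frac{\sin(tT|\nabla|)}{T|\nabla|}g\Big),\qquad |t|\le\pi.
\]
For dyadic $K\ge1$, let $E_K$ be the spatial projection onto $K\le\jb\omega<2K$.

\begin{lem}[Free evolution]\label{lem:free}
We have
\[
\|W(f,g)\|_{\X^{r,\alpha}}\lesssim\sup_KK^{r+\alpha}\big(\|E_Kf\|_{L^2}+K^{-1}\|E_Kg\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
The time Fourier coefficients of $\chi(t)\cos(t\omega)$ and $\jb\omega\chi(t)\sin(t\omega)/\omega$ decay faster than any power of $\mu=\jb{|\tau|-\omega}$, uniformly in $\omega$. On the support of $E_KQ_{N,L}$, we have $K\lesssim N\lesssim K\mu$ and $L\lesssim K\mu^2$. Hence
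\[
N^\alpha L^r\lesssim (K/N)K^{r+\alpha}\mu^{\alpha+2r+1}.
\]
We sum the absolute values of the coefficients in $\tau$, take the $\ell^2$-norm in $k$, and sum over $K\lesssim N$.
\end{proof}

\begin{lem}[Duhamel operator]\label{lem:duh}
There is a linear operator $\mathcal I$ on $C^\infty(\T^{1+d})$, which preserves real functions and commutes with spatial multipliers, such that
\[
\Box\mathcal IG=G\ \text{ for }|t|\le1,\qquad \mathcal IG(0)=\partial_t\mathcal IG(0)=0,\qquad \|\mathcal IG\|_{\X^{r,\alpha}}\lesssim\|G\|_{\X^{r-1,\alpha}}.
\]
\end{lem}

\begin{proof}
Choose real $\chi_\pm\in C^\infty(\T)$ equal to $e^{\pm t}$ on $[-1,1]$, and set
\[
v=\chi_+\Box_1^{-1}(\chi_-G),\qquad \mathcal IG=v-W(v(0),\partial_tv(0)).
\]
Since $\Box e^t=e^t\Box_1$, the equation and the initial conditions hold. Lemma \ref{lem:mult} gives the required bound for $v$. Normalize $\|v\|_{\X^{r,\alpha}}=1$. If $E_KQ_{N,L}\ne0$, then either $N\sim K$, or $N\gg K$ and $L\sim N^2$. By Bernstein's inequality in time and $2r>1$, we obtain for $j=0,1$ that
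\[
\|E_K\partial_t^jv(0)\|_{L^2}\lesssim K^{j-\alpha}\sum_{L\gtrsim K}L^{-r}+\sum_{N\gg K}N^{j-\alpha-2r}\lesssim K^{j-\alpha-r}.
\]
Lemma \ref{lem:free} now bounds the second term of $\mathcal IG$.
\end{proof}

\section{The reduced equation}\label{sec:red}

We eliminate the pressure by taking a curl in the reference variables, and we use the constraint to determine the divergence. For a matrix field $U$, put
\[
\mathcal N(U)=\det(I+U)-1-\operatorname{tr}U,\qquad \mathcal B(U)=(\Box U)^\top U-U^\top\Box U.
\]
Thus $\mathcal N$ is a sum of monomials of degrees $2,\dots,d$, and $\mathcal B(U)$ is antisymmetric. Define
\[
\Gamma(U)=D\big(-\nabla\Delta^{-1}\mathcal N(U)+\mathcal I\Delta^{-1}\dv\mathcal B(U)\big).
\]

Let $\mathcal H$ be the space of pairs $h=(h_0,h_1)$ of real, divergence-free, mean-zero trigonometric polynomial vector fields. Fix amplitudes $\varepsilon_0\ge0$ and $\varepsilon_1>0$, and set
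\begin{equation}\label{eq:a}
\mathcal Wh=DW(\varepsilon_0|\nabla|^{-1}h_0,\varepsilon_1Th_1),\qquad a=(\varepsilon_0\jb T^r+\varepsilon_1T^r)\jb T^{s-r}.
\end{equation}
Since $\omega\jb\omega^{r-1}\le\omega^r$, and $\jb\omega\le\jb T|k|$ for $k\neq0$, Lemma \ref{lem:free} yields
\begin{equation}\label{eq:W}
\|\mathcal Wh\|_{\X^{r,\alpha}}\lesssim a\|h\|_{H^{r+\alpha}},\qquad 0\le\alpha\le\sigma.
\end{equation}
The Picard iterates are
\[
U_0[h]=0,\qquad U_{n+1}[h]=\mathcal Wh+\Gamma(U_n[h]).
\]
They are smooth and satisfy $U_n[\vartheta_yh]=\vartheta_yU_n[h]$.

\begin{lem}\label{lem:red}
Suppose that $U_n[h]\to U$ in $C^3(\T^{1+d})$, and let $\xi=\Delta^{-1}\dv U$. Then $U=D\xi$, and $\phi(t,x)=x+\xi(t/T,x)$ is a classical solution of the first line of \eqref{eq:L} on $[-T,T]$, with
\[
\Le(\phi(0)-\id)=\varepsilon_0|\nabla|^{-1}h_0,\qquad \Le\partial_t\phi(0)=\varepsilon_1h_1.
\]
If $\varepsilon_0=0$ and $\|U\|_{L^\infty}$ is below a dimensional constant, then $\phi(0)=\id$ and $\partial_t\phi(0)=\varepsilon_1h_1$.
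\end{lem}

\begin{proof}
By definition, $U_n=D\xi_n$ with $\xi_n$ of mean zero. The map $\id+\xi_n$ has degree one, so $\mathcal N(U_n)$ has mean zero. By antisymmetry, $\dv\mathcal B(U_n)$ is divergence-free. Passing to the limit in the recursion, we obtain the stated initial conditions for $\Le\xi$ and
\begin{equation}\label{eq:red}
\dv\xi=-\mathcal N(U),\qquad \Le\Box\xi=\Delta^{-1}\dv\mathcal B(U)\qquad (|t|\le1).
\end{equation}
The first identity says that $\det(I+U)=1$. So $\id+\xi$ is a covering of degree one, and hence a volume-preserving diffeomorphism.

Let $f=\Box\xi$ and $v=U^\top f$. Since $v_i=\partial_i\xi_l\,f_l$, we have $Dv-(Dv)^\top=-\mathcal B(U)$. Moreover, $\Delta^{-1}\dv(Dv-(Dv)^\top)=\Le v$. The second identity in \eqref{eq:red} thus reads $\Le((I+U)^\top f)=0$. With $A=(I+U)^{-1}$, it follows that
\[
f=-A^\top\nabla p+A^\top e(t)
\]
for a periodic function $p$ and a vector $e(t)$. Changing variables by $\id+\xi$ shows that $A^\top\nabla p$ has mean zero and that $A$ has mean $I$. As $f$ has mean zero, $e(t)=0$. This is the equation in \eqref{eq:L}, with $q\circ\phi=T^{-2}p$.

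If $\varepsilon_0=0$, then $U(0)=-D\nabla\Delta^{-1}\mathcal N(U(0))$. For small $U$ this gives $\|U(0)\|_{L^2}\le\frac12\|U(0)\|_{L^2}$, so $U(0)=0$. Differentiating the first identity in \eqref{eq:red} then gives $\dv\partial_t\xi(0)=0$.
\end{proof}

The next lemma contains the cancellation described in the introduction.

\begin{lem}[Averaging over translations]\label{lem:cancel}
Let $h=P_{\le R}h\in\mathcal H$, $n\ge1$ and $K>0$. Let $R'>d^{n-1}R$ be an integer, and let $Z=(2\pi/R')\Z^d/2\pi\Z^d$. Then the spatial frequencies of
\[
\frac1{\#Z}\sum_{y\in Z}U_n[P_{\le K}h+\vartheta_yP_{>K}h]
\]
have length at most $d^{n-1}K$.
\end{lem}

\begin{proof}
By induction, $U_n[h]$ is a finite sum of terms $c(t)e^{i(k_1+\dots+k_p)\cdot x}$ with $p\le d^{n-1}$, where $c$ is multilinear in $\widehat h(k_1),\dots,\widehat h(k_p)$. Translating $P_{>K}h$ multiplies such a term by $e^{ik^*\cdot y}$, where $k^*$ is the sum of those $k_i$ with $|k_i|>K$. Since $|k^*|<R'$, the average vanishes unless $k^*=0$. In that case $|k_1+\dots+k_p|\le pK$.
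\end{proof}

\section{The iterates $U_n$}

\subsection{Bilinear estimates}

The following two lemmas are proved in Section \ref{sec:bil}.

\begin{lem}\label{lem:bil}
If $(b_1,b_2,b_3)$ is one of $(r,r,r)$, $(r,r-1,r-1)$ and $(r-1,r,r-1)$, then
\[
\|v_1v_2\|_{\X^{b_3}}\lesssim\|v_1\|_{\Y^{b_1}}\|v_2\|_{\X^{b_2}}.
\]
\end{lem}

\begin{lem}\label{lem:Gamma}
There is a constant $C_0$ such that, if $\|U\|_\Y,\|V\|_\Y\le\rho\le1$ and $0\le\alpha\le d+3$, then
\[
\|\Gamma(U)-\Gamma(V)\|_\X\le C_0\rho\|U-V\|_\X,\qquad \|\Gamma(U)\|_{\X^{r,\alpha}}\le C_0\rho\|U\|_{\X^{r,\alpha}}.
\]
\end{lem}

\subsection{Conditional control of the iterates}

Set $\beta=d^{-d/\delta}\le1/2$. We fix $\rho\in(0,1]$ so small that $C_0\rho\le\beta$, and that $\|U\|_\Y\le\rho$ implies the smallness required in Lemma \ref{lem:red}. Consider the decreasing sets
\[
\G_n=\{h\in\mathcal H:\ \|U_j[h]\|_\Y\le\rho\text{ for }0\le j\le n\}.
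\]
Note that $\G_0=\mathcal H$.

\begin{prop}\label{prop:det}
If $h,h'\in\G_n$, $0\le j\le n+1$ and $0\le\alpha\le d+3$, then
\begin{align}
\|U_j[h]-U_j[h']\|_\X&\lesssim a\|h-h'\|_{H^r},\label{eq:lip}\\
\|U_j[h]\|_{\X^{r,\alpha}}&\le2\|\mathcal Wh\|_{\X^{r,\alpha}},\label{eq:tame}\\
\|U_{n+1}[h]-U_j[h]\|_\X&\lesssim\beta^ja\|h\|_{H^r}.\label{eq:geo}
\end{align}
\end{prop}

\begin{proof}
For $i\le n$, Lemma \ref{lem:Gamma} gives
\[
\|U_{i+1}[h]-U_{i+1}[h']\|_\X\le\|\mathcal W(h-h')\|_\X+\beta\|U_i[h]-U_i[h']\|_\X.
\]
With \eqref{eq:W}, this proves \eqref{eq:lip}. The second estimate of that lemma proves \eqref{eq:tame} in the same way. Finally, $\|U_{i+1}[h]-U_i[h]\|_\X\le\beta^i\|\mathcal Wh\|_\X$ for $i\le n$, which sums to \eqref{eq:geo}.
\end{proof}

The proposition controls $U_{n+1}$ in $\X$ using only the $\Y$-norms of earlier iterates. This is what allows the induction in the next section.

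\section{Probabilistic $L^\infty$-estimates}

From now on, $h=(h_0,h_1)$ is a pair of independent Gaussian fields of regularity $s$. To use Lemma \ref{lem:cancel} inductively, we must treat all relative translations of its dyadic pieces together. Let $\M$ be the set of operators
\begin{equation}\label{eq:m}
m=\sum_{R\le R_0}\vartheta_{y_R}P_R,
\end{equation}
where $R,R_0\ge1$ are dyadic and $y_R\in\T^d$. These are contractions on every Sobolev space, and $mh\in\mathcal H$. The set $\M$ contains the dyadic truncations and is stable under composition with translations.

\begin{prop}\label{prop:prob}
Outside an event of probability at most $C\exp(-ca^{-2})$, we have $h\in H^{r+\sigma}$ and $mh\in\G_n$ for all $m\in\M$ and $n\ge0$.
\end{prop}

We recall the Gaussian concentration inequality \cite{Ledoux}. If $g$ is a standard Gaussian vector in a Euclidean space and $G$ is a real $\Lambda$-Lipschitz function, then
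\begin{equation}\label{eq:conc}
\mathbb P(|G(g)-\mathbb EG(g)|>x)\le2e^{-x^2/(2\Lambda^2)}.
\end{equation}

\begin{lem}\label{lem:conc}
Let $G$ be real and $\Lambda$-Lipschitz on a Borel set $S$. If $g,g'$ are standard Gaussian vectors, not necessarily independent, then
\[
\mathbb P\big(g,g'\in S,\ |G(g)-G(g')|>2x\big)\le4e^{-x^2/(2\Lambda^2)}.
\]
\end{lem}

\begin{proof}
We may assume that $S\neq\emptyset$. The function $z\mapsto\inf_{z'\in S}(G(z')+\Lambda|z-z'|)$ is a $\Lambda$-Lipschitz extension of $G$. Apply \eqref{eq:conc} to it at $g$ and at $g'$. The two expectations agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prob}]
We may assume that $a$ is small. Let $\lambda\ge1$ be a parameter, to be chosen at the end.

\medskip\noindent\textbf{Step 1: Discretization.}
Fix an integer $B\ge d/\sigma$. For dyadic $M\ge2$, let $n_M=\lceil\delta\log_dM\rceil$. Let $K_M$ be the largest integer power of two, possibly less than one, with $K_M\le M^{1-\delta}/2$. Then
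\begin{equation}\label{eq:nM}
\beta^{n_M}\le M^{-d},\qquad d^{n_M-1}\le M^\delta,\qquad d^{n_M-1}K_M\le M/2.
\end{equation}
Let $Z_M=2\pi M^{-2B}\Z^d/2\pi\Z^d$. Let $\M_M$ consist of the operators \eqref{eq:m} with $R_0\le M^B$ and all $y_R\in Z_M$. It has at most $\exp(C\log^2M)$ elements. Given $m\in\M$, we discard the shells above $M^B$ and round the remaining $y_R$. This produces $\widetilde m\in\M_M$ with
\begin{equation}\label{eq:net}
\|(m-\widetilde m)h\|_{H^r}\lesssim(M^{-B\sigma}+M^{-B})\|h\|_{H^{r+\sigma}}\lesssim M^{-d}\|h\|_{H^{r+\sigma}}.
\end{equation}
For $m\in\M_M$ and $y\in Z_M$, let $m^y\in\M_M$ be obtained by replacing $y_R$ with $y_R+y$ for all $R>K_M$.

Let $\mathcal L_M$ be the set of real linear functionals given by the matrix entries of
\[
L^r(P_MQ_{N,L}U)(t,0)\qquad\text{and}\qquad L^{r-1}(P_MQ_{N,L}\Box U)(t,0),
\]
where $N^\delta<M$ and $t\in\frac{2\pi}{16N}\Z/2\pi\Z$. There are $O(M^C)$ of them. By \eqref{eq:bern},
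\begin{equation}\label{eq:ell}
|\ell(U)|\lesssim M^{d/2}\|U\|_\X\qquad(\ell\in\mathcal L_M).
\end{equation}
Since $P_M$ removes the frequencies $|k|\le M/2$, Lemma \ref{lem:cancel} and \eqref{eq:nM} give
\begin{equation}\label{eq:zero}
\sum_{y\in Z_M}\ell(U_j[m^yh])=0\qquad(1\le j\le n_M,\ m\in\M_M,\ \ell\in\mathcal L_M).
\end{equation}

\medskip\noindent\textbf{Step 2: The exceptional event.}
For $M,j,m,\ell$ as in \eqref{eq:zero} and $y\in Z_M$, consider the event
\begin{equation}\label{eq:bad}
mh,\,m^yh\in\G_{j-1}\qquad\text{and}\qquad |\ell(U_j[mh])-\ell(U_j[m^yh])|>\lambda aM^{-\sigma}.
\end{equation}
It is measurable, because the iterates are polynomials in finitely many Gaussians and their $\Y$-norms are lower semicontinuous functions of these variables.

Condition on the Gaussians with $|k|\le K_M$. Let $g$ be the standard real Gaussian vector formed by the remaining independent variables that enter $mh$. By \eqref{eq:data}, the map $g\mapsto mh\in H^r$ has Lipschitz constant $O(K_M^{r-s-d/2})$. Let $S$ be the set of $g$ for which $mh\in\G_{j-1}$. By \eqref{eq:lip} and \eqref{eq:ell}, the function $G(g)=\ell(U_j[mh])$ is Lipschitz on $S$, with constant
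\[
\Lambda\lesssim aM^{d/2}K_M^{-2\sigma-d/2}\lesssim aM^{-2\sigma+\delta d}=aM^{-\sigma-\delta}.
\]
Here we used $2\sigma\le d/2$ and \eqref{eq:par}.

Replacing $m$ by $m^y$ multiplies each remaining complex Gaussian by $e^{ik\cdot y}$. It therefore replaces $g$ by another standard Gaussian vector $g'$. By Lemma \ref{lem:conc} and Fubini's theorem, the event \eqref{eq:bad} has probability at most $4\exp(-c\lambda^2M^{2\delta})$. The union of all these events has probability at most
\[
C\sum_{M\ge2}\exp\big(C\log^2M-c\lambda^2M^{2\delta}\big)\le C'e^{-c'\lambda^2}.
\]

Furthermore, $\mathbb E\|h\|_{H^{r+\sigma}}^2\lesssim\sum_{k\neq0}|k|^{-d-2\sigma}\lesssim1$. Applying \eqref{eq:conc} to the norms of the Fourier truncations gives $\mathbb P(\|h\|_{H^{r+\sigma}}>\lambda)\le Ce^{-c\lambda^2}$. For the rest of the proof, we assume that $\|h\|_{H^{r+\sigma}}\le\lambda$ and that none of the events \eqref{eq:bad} occurs.

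\medskip\noindent\textbf{Step 3: Induction on $n$.}
Suppose that $mh\in\G_n$ for all $m\in\M$, which is true for $n=0$. Fix $m\in\M$, $M\ge2$ and $\ell\in\mathcal L_M$. Let $j=\min(n+1,n_M)$, and let $\widetilde m$ be as in \eqref{eq:net}. By the induction hypothesis, $\widetilde m^yh\in\G_{j-1}$ for all $y\in Z_M$. Since \eqref{eq:bad} does not occur, averaging over $y$ and using \eqref{eq:zero} gives
\[
|\ell(U_j[\widetilde mh])|\le\lambda aM^{-\sigma}.
\]
By \eqref{eq:lip}, \eqref{eq:geo}, \eqref{eq:nM} and \eqref{eq:net},
\[
\|U_{n+1}[mh]-U_j[mh]\|_\X+\|U_j[mh]-U_j[\widetilde mh]\|_\X\lesssim\lambda aM^{-d}.
\]
With \eqref{eq:ell}, we conclude that
\begin{equation}\label{eq:point}
|\ell(U_{n+1}[mh])|\lesssim\lambda aM^{-\sigma}\qquad(m\in\M,\ \ell\in\mathcal L_M).
\end{equation}

Replacing $m$ by $\vartheta_xm$ extends this bound from the spatial origin to every $x\in\T^d$. In time, a $Q_{N,L}$-block is a trigonometric polynomial of degree at most $2N$. By Bernstein's inequality, its supremum is at most twice its maximum over $16N$ equally spaced points. Writing $U=U_{n+1}[mh]$, we obtain
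\[
L^r\|P_MQ_{N,L}U\|_{L^\infty}+L^{r-1}\|P_MQ_{N,L}\Box U\|_{L^\infty}\lesssim\lambda a
\begin{cases}M^{-\sigma},&M>N^\delta,\\ M^{d/2}N^{-\sigma},&M\le N^\delta.\end{cases}
\]
The first case comes from \eqref{eq:point}. The second follows from \eqref{eq:bern}, \eqref{eq:tame} and \eqref{eq:W} with $\alpha=\sigma$. The sum of the right-hand side over $M$ is
\[
\lesssim\lambda a\big(N^{-\delta\sigma}+N^{\delta d/2-\sigma}\big)\lesssim\lambda aN^{-\kappa}.
\]
Thus $\|U_{n+1}[mh]\|_\Y\le C_1\lambda a$, where $C_1$ depends only on $d,r,s$. The choice $\lambda=\rho/(C_1a)$ closes the induction and gives the stated probability.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:long}]
We first take arbitrary $T,\varepsilon_0,\varepsilon_1$ and work outside the exceptional event of Proposition \ref{prop:prob}. In the two convergence arguments below, constants may depend on $T$.

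\medskip\noindent\textbf{Truncated data.}
For dyadic $K\ge1$, we have $P_{\le K}h\in\bigcap_n\G_n$. By \eqref{eq:geo} and \eqref{eq:tame}, its iterates are Cauchy in $\X$ and bounded in $\X^{r,d+3}$. By interpolation, they are Cauchy in $\X^{r,d/2+3}$. This norm controls the $C^3$-norm by Bernstein's inequality, since $\sum_{N,L}L^{-r}<\infty$. Lemma \ref{lem:red} shows that the limit $U^K=D\xi^K$ defines a classical solution $\phi^K$ on $[-T,T]$. Passing to the limit in each block, we obtain
\begin{equation}\label{eq:UK}
\|U^K\|_\Y\le\rho,\qquad \|U^K-U^{K'}\|_\X\lesssim a\|P_{\le K}h-P_{\le K'}h\|_{H^r}.
\end{equation}

\medskip\noindent\textbf{Removal of the truncation.}
By \eqref{eq:UK}, we have $\|Q_{N,L}D\xi^K\|_{L^\infty}\lesssim N^{-\kappa}L^{-r}$. These bounds sum in $L$ to $O(N^{-r-\kappa})$, and the blocks have spatial frequency $O(N)$. As $r+\kappa<1$, it follows that $D\xi^K$ is bounded in $L^\infty_tC^{r+\kappa}_x$.

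For $\partial_t\xi^K=\Delta^{-1}\dv\partial_tU^K$, we distinguish two cases. If $L\ll N^2$, the block has $|k|\sim N/T$. Then $\|Q_{N,L}\partial_t\xi^K\|_{L^\infty}\lesssim N^{-\kappa}L^{-r}$, and we argue as before. If $L\sim N^2$, we use that $\Delta^{-1}\dv$ maps $L^\infty$ to $C^{r+\kappa}$. This gives
\[
\|Q_{N,L}\partial_t\xi^K\|_{L^\infty_tC^{r+\kappa}_x}\lesssim N^{1-2r},
\]
which is summable.

Thus $\nabla_{t,x}\xi^K$ is bounded in $L^\infty_tC_x^{r+\kappa}$, and its block expansion converges in $L^\infty$ uniformly in $K$. Each block involves finitely many frequencies and converges as $K\to\infty$ by \eqref{eq:UK}. Hence $\xi^K$ converges in $C^1_{t,x}$. By interpolation, $\nabla_{t,x}\xi^K$ converges in $C_tC^r_x$.

The limit $\phi$ of the $\phi^K$ has $\det D\phi=1$, so each $\phi(t)$ is a volume-preserving diffeomorphism. The inverse maps and the Eulerian fields converge uniformly. The pressures, normalized to have mean zero, converge in $C_tL^2_x$. Therefore $\phi$ is a $C^r$-solution. It has the initial conditions of Lemma \ref{lem:red}, and it is unique by Proposition \ref{prop:uniq}.

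\medskip\noindent\textbf{Choice of parameters.}
For Theorem \ref{thm:main}, take $\varepsilon_0=0$, $\varepsilon_1=1$ and $h=(0,u_0)$. Then $a\sim T^r$ by \eqref{eq:a}. For Theorem \ref{thm:long}, we decrease $s$ if necessary, so that $s>r$ and $\gamma s<1$. With $\varepsilon_0=\varepsilon_1=\varepsilon$ and $T=\varepsilon^{-\gamma}$, we have $a\lesssim\varepsilon^{1-\gamma s}$. In both cases, Proposition \ref{prop:prob} gives the claimed probability.
\end{proof}

\section{Proof of the bilinear estimates}\label{sec:bil}

\begin{proof}[Proof of Lemma \ref{lem:bil}]
Normalize both norms on the right to one. Suppose that
\[
Q_{N_3,L_3}(Q_{N_1,L_1}v_1\cdot Q_{N_2,L_2}v_2)\ne0.
\]
By \eqref{eq:sub}, each $L_i$ is at most a constant times the product of the other two. The same holds for the $N_i$. Since $0<1-r\le r$, it follows that
\[
L_3^r\lesssim L_1^rL_2^r,\qquad L_2^{1-r}\lesssim L_1^rL_3^{1-r},\qquad L_1^{1-r}\lesssim L_2^rL_3^{1-r}.
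\]
These are the three cases of $L_3^{b_3}\lesssim L_1^{b_1}L_2^{b_2}$. By Lemma \ref{lem:mult} and H\"older's inequality,
\[
L_3^{b_3}\|Q_{N_3,L_3}(Q_{N_1,L_1}v_1\cdot Q_{N_2,L_2}v_2)\|_{L^\infty_tL^2_x}\lesssim N_1^{-\kappa}.
\]
Fix $N_1,N_3,L_3$. Since $L_1\lesssim N_1^2$, the constraints above leave $O(\log(2N_1))$ choices for each of $L_1,N_2,L_2$. The sum of $N_1^{-\kappa}\log^3(2N_1)$ over dyadic $N_1$ is finite.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Gamma}]
By Lemmas \ref{lem:mult} and \ref{lem:duh}, it suffices to estimate $\mathcal N$ in $\X^{r,\alpha}$ and $\mathcal B$ in $\X^{r-1,\alpha}$.

Each term of $\mathcal N(U)-\mathcal N(V)$ is an entry of $U-V$ multiplied by between $1$ and $d-1$ entries of $U$ or $V$. We apply the first case of Lemma \ref{lem:bil} once for each of these factors. Each term of $\mathcal B(U)-\mathcal B(V)$ has the form $U\cdot\Box(U-V)$ or $\Box V\cdot(U-V)$. These are covered by the other two cases. This proves the difference estimate.

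For the second estimate, let $S_{<N}$ have symbol $\psi(2\nu/N)$, and let $S_{\ge N}=1-S_{<N}$. These operators are convolutions with measures of uniformly bounded mass, so they are bounded in all our norms. From their supports,
\begin{equation}\label{eq:equiv}
\|v\|_{\X^{b,\alpha}}\sim\sup_{N\ge1}N^\alpha\|S_{\ge N}v\|_{\X^b}.
\end{equation}
Fix a power of two $\theta\le1/(2d)$. For $p\le d$ and $\theta N\ge1$, the operator $S_{\ge N}$ annihilates $\prod_{i\le p}S_{<\theta N}v_i$. Therefore
\[
S_{\ge N}(v_1\cdots v_p)=S_{\ge N}\sum_{j=1}^p\Big(\prod_{i<j}S_{<\theta N}v_i\Big)(S_{\ge\theta N}v_j)\Big(\prod_{i>j}v_i\Big).
\]
Apply this to the monomials of $\mathcal N(U)$ and $\mathcal B(U)$. In Lemma \ref{lem:bil}, we place the factor carrying $S_{\ge\theta N}$ in $\X^r$ or $\X^{r-1}$, and the other factors in $\Y^r$ or $\Y^{r-1}$. This gives
\[
\|S_{\ge N}\mathcal N(U)\|_{\X^r}+\|S_{\ge N}\mathcal B(U)\|_{\X^{r-1}}\lesssim\rho\|S_{\ge\theta N}U\|_\X\lesssim\rho N^{-\alpha}\|U\|_{\X^{r,\alpha}}.
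\]
For $\theta N<1$, the final bound follows from the first part of the proof with $V=0$. Now use \eqref{eq:equiv}.
\end{proof}

\appendix
\section{Uniqueness of $C^r$-solutions}

\begin{prop}\label{prop:uniq}
Let $1/2<r<1$, and let $\phi,\phi'$ be $C^r$-solutions on a compact interval containing $0$. Then $E(t)=\|\nabla_{t,x}(\phi-\phi')(t)\|_{L^2}^2$ satisfies $E(t)\le e^{C|t|}E(0)$, where $C$ depends on the $L^\infty_tC^r_x$-norms of $\nabla_{t,x}\phi$ and $\nabla_{t,x}\phi'$. In particular, a $C^r$-solution is determined by its initial data.
\end{prop}

\begin{proof}
Constants may depend on the norms in the statement, and primes refer to the second solution. Write $V_0=\partial_t\phi$, $V_j=\partial_j\phi$, $v_\mu=V_\mu\circ\phi^{-1}$ and $A=(D\phi)^{-1}$. Let $\iota_0=1$ and $\iota_j=-1$ for $1\le j\le d$.

\medskip\noindent\textbf{Step 1: The pressure.}
Up to a function of time,
\[
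q=-\Delta^{-1}\dv\dv\sum_{\mu=0}^d\iota_\mu v_\mu\otimes v_\mu.
\]
Let $q=\sum_{N\ge1}q_N$ be a smooth decomposition into dyadic annuli. Then $q_N$ is the convolution over $\R^d$ of $\sum\iota_\mu v_\mu\otimes v_\mu$ with $\mathcal K_N=N^d\mathcal K(N\cdot)$, for a fixed matrix-valued Schwartz function $\mathcal K$. Since $\dv v_\mu=0$, subtracting a constant vector from $v_\mu$ does not change $q_N$. We differentiate the convolution, evaluate it at $\phi(x)$, choose these constants to be $V_\mu(x)$, and change variables. With $\delta_zV=V(x+z)-V(x)$, this gives for $j=0,1$
\begin{equation}\label{eq:ker}
(\nabla^jq_N)(\phi(x))=\sum_\mu\iota_\mu\int_{\R^d}(\nabla^j\mathcal K_N)(-\delta_z\phi):(\delta_zV_\mu\otimes\delta_zV_\mu)\,dz.
\end{equation}
We have $|\delta_z\phi|\sim|\delta_z\phi'|\sim|z|$ and $|\delta_zV_\mu|\lesssim|z|^r$. Hence \eqref{eq:ker} is $O(N^{j-2r})$.

Next, $\delta_z\phi$ and $\delta_z\phi'$ can be joined by a path of length $O(|\delta_z(\phi-\phi')|)$ that stays at distance $\gtrsim|z|$ from the origin. Thus
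\[
|\nabla^j\mathcal K_N(-\delta_z\phi)-\nabla^j\mathcal K_N(-\delta_z\phi')|\lesssim N^{d+j+1}\jb{Nz}^{-d-4}|\delta_z(\phi-\phi')|.
\]
Moreover, $\|\delta_z(\phi-\phi')\|_{L^2_x}\le|z|E^{1/2}$ and $\|\delta_z(V_\mu-V_\mu')\|_{L^2_x}\le2E^{1/2}$. By Minkowski's inequality, the difference of \eqref{eq:ker} for the two solutions has $L^2$-norm $O(N^{j-r}E^{1/2})$.

Put $p_N=q_N\circ\phi$, so that $\nabla p_N=(D\phi)^\top(\nabla q_N)\circ\phi$. We have shown that
\begin{equation}\label{eq:p}
\|p_N\|_{C^1}\lesssim N^{1-2r},\qquad \|p_N-p_N'\|_{L^2}+N^{-1}\|\nabla(p_N-p_N')\|_{L^2}\lesssim N^{-r}E^{1/2}.
\end{equation}
In particular, $p=\sum_Np_N$ converges in $C_tC^1_x$. We may therefore test the first equation of \eqref{eq:E} with $C^1$ functions of the form $\varphi\circ\phi^{-1}$. This yields $(\partial_t^2-\Delta)\phi=-A^\top\nabla p$.

\medskip\noindent\textbf{Step 2: The energy.}
By a change of variables, $AV_0$ and the columns of $A$ are divergence-free in distributions. Let $H=A-A'$. Its columns are divergence-free, and $\|H\|_{L^2}\lesssim E^{1/2}$. The energy identity for the linear wave equation gives
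\begin{align*}
\frac12\frac{dE}{dt}&=-\int\big(A^\top\nabla p-(A')^\top\nabla p'\big)\cdot(V_0-V_0')\,dx\\
&=\int\big(\nabla p\cdot HV_0'-\nabla p'\cdot HV_0\big)\,dx\\
&=\int\nabla(p-p')\cdot HV_0'\,dx-\int\nabla p'\cdot H(V_0-V_0')\,dx.
\end{align*}
The last integral is $O(E)$, since $\nabla p'$ is bounded.

For the other integral, let $\pi_N=p_N-p_N'$, and let $\widetilde V_N$ be a mollification of $V_0'$ at scale $N^{-1}$. Then $\|V_0'-\widetilde V_N\|_{L^\infty}\lesssim N^{-r}$ and $\|D\widetilde V_N\|_{L^\infty}\lesssim N^{1-r}$. Integrating by parts,
\[
\int\nabla\pi_N\cdot HV_0'\,dx=\int\nabla\pi_N\cdot H(V_0'-\widetilde V_N)\,dx-\int\pi_N\operatorname{tr}(HD\widetilde V_N)\,dx.
\]
By \eqref{eq:p}, both terms are $O(N^{1-2r}E)$. Since $r>1/2$, we can sum over $N$ and obtain $|dE/dt|\lesssim E$. Gronwall's inequality completes the proof.
\end{proof}

\end{document}
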